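\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{{\rm e}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Adiabatic barriers and stretched exponential conductivity bounds
for the disordered nonlinear Schr\"odinger chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take a discrete nonlinear Schr\"odinger chain with random on-site
frequencies, in thermal equilibrium, with hopping and nonlinearity of
size at most $\eps$. Basko predicted that its conductivity behaves as
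$\exp(-C\ln^3(1/\eps))$. We show that the Green--Kubo integral of the
norm current falls far below this value. Truncated at time $t$, it is
bounded by a negative power of $t$ up to stretched exponential times,
and it becomes smaller than $\exp(-\eps^{-a})$ for any $a<1/3$. At
infinite temperature, and with a stretched exponentially weak
dephasing, the same bound holds for the untruncated integral and any
$a<1/2$. The cause is a family of rare stretches of the disorder, at
which the norm lying on one side is an adiabatic invariant. The bounds
hold in the thermodynamic limit, for almost every realization of the
disorder.
\end{abstract}

\section{Introduction}

In 1986 Fr\"ohlich, Spencer and Wayne \cite{FSW} began the mathematical
study of Anderson localization in the presence of a weak nonlinearity.
At positive density localization is expected to give way to a very slow
diffusion, and the problem is to find how slow. The reference answer is
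due to Basko \cite{Bas}, who analyzed Arnold diffusion in the disordered
nonlinear Schr\"odinger (NLS) chain. When hopping and nonlinearity are
both of size $\eps$, he predicted that the conductivity of the conserved
norm $\sum_x|\psi_x|^2$ behaves as
\begin{equation}\label{basko}
\sigma\approx\exp\left(-C\ln^3(1/\eps)\right) .
\end{equation}
Here we prove that the Green--Kubo integral passes below
\eqref{basko} and goes on to values smaller than $\exp(-\eps^{-a})$.
For the Hamiltonian dynamics this concerns the integral truncated at a
stretched exponential time. With a stretched exponentially weak noise,
at infinite temperature, it concerns the whole integral. We know of no
earlier rigorous bound of this strength for the model.

\vskip5pt

Slow transport in disordered classical chains has been studied
numerically in many works (see e.g. \cite{OPH,KKK}). On the rigorous
side, Huveneers \cite{Huv} proved that the thermal conductivity, either
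truncated at a time $\eps^{-n}$ or regularized by a noise of strength
$\eps^n$, vanishes faster than any given power of $\eps$ when $n$ is
large. Results of this kind were later obtained without disorder
\cite{DH} and away from the atomic limit \cite{DHP}. For data of finite
norm, localization is known to persist for times of any polynomial order
\cite{WZ}, and up to $\exp(c\ln^2(1/\eps)/\ln\ln(1/\eps))$
\cite{BFG,CSZ}. All these time scales are shorter than the inverse of
\eqref{basko}, so none of these results can test the prediction.

Our starting point is the averaging theorem of Maiocchi, Bambusi and
Carati for the FPU chain \cite{MBC}, which develops the method of
\cite{C,CM} (see \cite{BCM} for a survey). One looks for an adiabatic
invariant close to a \emph{packet} $\sum_x\nu_xI_x$ of actions, and
estimates its time derivative in the $L^2$ norm of the Gibbs measure.
The corrections contain ratios $(k\cdot\nu)/(k\cdot\omega)$, with $k$ an
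integer vector and $\omega$ the frequencies. The idea of \cite{MBC} is
that small denominators do no harm if the weights $\nu$ make the
numerator vanish with them. In the FPU chain this can be arranged at the
first order of the construction. In a diatomic chain a spectral gap
allows one to go further \cite{Mai}.

Two difficulties arise when this idea is applied to transport. The first
is that the weights are now dictated by the problem: to control the
current through the bond $(b,b+1)$ one needs $\nu_x=0$ for $x\le b$ and
$\nu_x=1$ for $x>b$. We therefore keep the weights and select the
\emph{frequencies}, by looking for places where $|\omega_x-\nu_x|\le
\delta$ on $\ell$ sites at each side of the bond. Such a stretch, which
we call a barrier, is full of resonances. However $k\cdot\nu$ is an
integer and differs from $k\cdot\omega$ by at most $\delta|k|_1$. Up to
an order comparable to $1/\delta$, a denominator can thus be small only
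if its numerator is zero. We are left with a one-frequency averaging
problem, of the kind for which exponential estimates are known
\cite{Nei,BGG,ADHH}. We solve it with the finite difference method of
Gelfreich and Vieiro \cite{GV}.

The second difficulty is that barriers are rare: their density is about
$\delta^{2\ell}$. Rare insulating stretches govern one-dimensional
transport only when their resistance outweighs their rarity. This is the
Griffiths mechanism of \cite{AGK}, made rigorous for other models in
\cite{DHO,DGHP}. A normal form of order $\ell$ leaves a remainder of
about $(\ell\delta)^\ell$, which is too large for this purpose. We go
instead to the higher order $\ell\ln(1/\eps)$, and we show that the
invariant depends on the two ends of the barrier only through terms of
size about $\eps^\ell$. Since $\delta$ can be taken much larger than
$\eps$, the resistance then wins.

\vskip10pt

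Sect.~\ref{sec:results} describes the model and states the results.
The adiabatic invariant is constructed in Sect.~\ref{sec:main}, where we
first deduce Theorem~\ref{th:main} from the technical
Lemma~\ref{lem:main} and then prove that lemma. In
Sect.~\ref{sec:cond} we pass from single barriers to the conductivity.
Appendix~\ref{app} contains the estimates on the Gibbs measure.

\section{Conductivity estimates for the disordered NLS chain}
\label{sec:results}

The chain has phase space $\mathbb C^L$, Hamiltonian
\begin{equation}\label{H}
H=\sum_{x=1}^L\Big(\omega_x|\psi_x|^2+\frac g2|\psi_x|^4\Big)
-\tau\sum_{x=1}^{L-1}\big(\bar\psi_x\psi_{x+1}+\psi_x\bar\psi_{x+1}\big)\ ,
\end{equation}
and equations of motion $i\dot\psi_x=\partial H/\partial\bar\psi_x$. The
frequencies $\omega_x$ are independent and uniformly distributed in
$[0,1]$. Throughout the paper
$$
0\le\tau,g\le\eps\ ,\qquad \lambda:=\ln(1/\eps)\ ,
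$$
and $\eps$ is small. Besides $H$, the flow conserves the norm
$N=\sum_xI_x$, where $I_x=|\psi_x|^2$. The norm to the right of $b$, its
current and the total current are
$$
N_b:=\sum_{x>b}I_x\ ,\qquad
j_b:=\dot N_b=2\tau\,{\rm Im}(\bar\psi_b\psi_{b+1})\ ,\qquad
J:=\sum_{b=1}^{L-1}j_b\ .
$$
A function is called even or odd according to its parity under
$\psi\mapsto\bar\psi$. This map reverses time, so the time derivative of
an even function is odd.

Fix $\beta\ge0$ and $\mu>0$. For each realization of the frequencies,
$\langle\cdot\rangle$ denotes the average in the invariant probability
measure with density proportional to $\e^{-\beta H-\mu N}$. We write
$\|\cdot\|$ for its $L^2$ norm, $\Var$ for the variance, and $\nabla$
for the gradient in $\mathbb R^{2L}$. The letter $C$ denotes constants
which depend only on $\beta$ and $\mu$. The Green--Kubo conductivity at
time $t$ is
\begin{equation}\label{GK}
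\sigma(t):=\limsup_{L\to\infty}\frac1{2tL}
\Big\|\int_0^tJ(s)\,\dif s\Big\|^2
=\limsup_{L\to\infty}\frac1L\int_0^t\Big(1-\frac st\Big)
\langle J(s)J\rangle\,\dif s\ .
\end{equation}

Given an integer $\ell\ge2$, put
\begin{equation}\label{par}
n:=\lceil\ell\lambda\rceil\ ,\qquad\delta:=\frac1{1500\,n}\ ,\qquad
D:=(2\ell+2)\,\delta^{-2\ell}\ .
\end{equation}

\begin{definition}
A site $b$, with $\ell<b<L-\ell$, is an $\ell$-barrier if
$$
\omega_x\le\delta\quad\text{for }b-\ell<x\le b\ ,\qquad
\omega_x\ge1-\delta\quad\text{for }b<x\le b+\ell\ .
$$
\end{definition}

This event has probability $\delta^{2\ell}$, and $D$ will be the mean
distance between the barriers that we use. All our results rest on the
following theorem.

\begin{theorem}\label{th:main}
There exist $\eps_0,c_0,C>0$, depending only on $\beta$ and $\mu$, with
the following property. Let $\eps\le\eps_0$ and $2\le\ell\le
c_0\eps^{-1/2}/\lambda$, and let $b$ be an $\ell$-barrier. Then there is
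a real even polynomial $\Psi_b$, depending only on the sites
$b-\ell<x\le b+\ell$, such that $\Phi_b:=N_b+\Psi_b$ satisfies
\begin{equation}\label{main1}
\|\dot\Phi_b\|+\|\nabla\dot\Phi_b\|\le\kappa^\ell\ ,\qquad
\|\nabla\Psi_b\|\le C\ ,\qquad\text{where }\kappa:=C\eps\lambda^2 .
\end{equation}
The polynomial $\dot\Phi_b$ depends only on the sites $b-\ell\le x\le
b+\ell+1$. At every point with $\max_x|\psi_x|\le1$ one also has
\begin{equation}\label{main2}
|\dot\Phi_b|\le\kappa^\ell\ ,\qquad|\Psi_b|\le C\eps\ell^2\lambda\ .
\end{equation}
\end{theorem}

\begin{remark}
The theorem is useful when $\kappa^\ell$ is small compared with $1/D$.
Fix $0<a<1/2$ and $\theta>0$, and suppose that $\ell\lambda\le
3\eps^{-a}$. Then $D\le(C\eps^{-a})^{2\ell}$. Hence, for $\eps$ small
depending on $a$ and $\theta$, Theorem~\ref{th:main} applies and
\begin{equation}\label{sizes}
D\le\e^{(2a+\theta)\ell\lambda}\ ,\qquad
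\kappa^\ell\le\e^{-(1-\theta)\ell\lambda}\ .
\end{equation}
\end{remark}

Our main result is the resulting bound on the conductivity.

\begin{theorem}\label{th:cond}
Let $0<a<1/3$ and $\eta>0$. There exist $K,\eps_1>0$ such that, for
$\eps\le\eps_1$ and almost every realization of the frequencies,
\begin{equation}\label{cond}
\sigma(t)\le t^{-\frac{1-3a}{1+a}+\eta}\qquad\text{for all}\quad
\eps^{-K}\le t\le\exp(\eps^{-a})\ .
\end{equation}
\end{theorem}

To remove the truncation in time we add a weak noise, as in
\cite{BH,Huv}. Let $\beta=0$. At the times of independent Poisson clocks
of rate $\gamma$, one for each site, replace the phase of $\psi_x$ by a
new uniformly distributed one. This changes no action and preserves the
measure. With $\mathbb E$ the expectation for the stationary process,
put
$$
\sigma_\gamma:=\limsup_{s\downarrow0}\ \limsup_{L\to\infty}\
\frac1L\int_0^\infty\e^{-st}\,\mathbb E[J(t)J(0)]\,\dif t\ .
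$$

\begin{theorem}\label{th:noise}
Let $\beta=0$, $0<a<1/2$ and $\eta>0$. There exist $K,\eps_1>0$ such
that, for $\eps\le\eps_1$ and almost every realization of the
frequencies,
\begin{equation}\label{noise}
\sigma_\gamma\le\gamma^{1-2a-\eta}\qquad\text{for all}\quad
\exp(-\eps^{-a})\le\gamma\le\eps^K\ .
\end{equation}
\end{theorem}

The comparison with \eqref{basko} is now immediate.

\begin{corollary}\label{cor:basko}
Each of the following holds almost surely if $\eps$ is small enough.
\begin{itemize}
\item[(i)] For some constant $K$, one has $\sigma(t)\le t^{-1/2}$
whenever $\eps^{-K}\le t\le\exp(\eps^{-1/8})$.
\item[(ii)] Given $0<a<1/3$, there is a time $t$ with
$\sigma(t)\le\exp(-\eps^{-a})$.
\item[(iii)] Given $0<a<1/2$, and for $\beta=0$, there is a positive
$\gamma\le\exp(-\eps^{-a})$ with $\sigma_\gamma\le\exp(-\eps^{-a})$.
\end{itemize}
\end{corollary}
\begin{proof}
For (i) take $a=1/8$ in \eqref{cond}, where $(1-3a)/(1+a)=5/9$. For (ii)
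and (iii) use the theorems with an exponent $a'$ slightly larger than
$a$ and with $\eta$ small, at $t=1/\gamma=\exp(\eps^{-a'})$.
\end{proof}

By (i), whatever the constant in \eqref{basko}, $\sigma(t)$ lies below
the predicted value from the time $\exp(2C\lambda^3)$ up to the time
$\exp(\eps^{-1/8})$. By (iii), the prediction fails for the untruncated
integral as soon as one adds a suitable noise, whose rate is far smaller
than \eqref{basko} itself.

\begin{remark}
We prove nothing about the limit $t\to\infty$ of $\sigma(t)$ at fixed
$\eps$ and without noise. Even its finiteness is unknown. For that limit
to obey \eqref{basko}, $\sigma(t)$ would have to rise again, by a
stretched exponential factor, after the time $\exp(\eps^{-1/8})$. We
prove no lower bounds. The results concern the norm and not the heat: a
term such as $I_bI_{b+1}$ commutes with $N_b$ but can transmit energy,
so \eqref{basko} may still describe the thermal conductivity.
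\end{remark}

Barriers also confine wave packets. The next statement is about the
chain on $\mathbb Z$. It covers longer times than \cite{WZ,CSZ}, at the
price of a larger confining region.

\begin{corollary}\label{cor:packet}
Let $0<a<1/2$ and $0<\eta<1$. There exist $K,\eps_1>0$ such that the
following holds for $\eps\le\eps_1$, $x_0\in\mathbb Z$ and
$\eps^{-K}\le t\le\exp(\eps^{-a})$. With probability at least
$1-\exp(-t^{\eta/3})$, every solution with $\sum_xI_x\le1$ satisfies
$$
\sum_{x>x_0+t^{2a+\eta}}I_x(s)\le\sum_{x>x_0}I_x(0)+\eps^{1-2a}
\qquad\text{for all }|s|\le t\ .
$$
\end{corollary}
\begin{proof}
Take $\ell=\lceil(1+\eta/4)\ln t/\lambda\rceil$. If $\theta$ is small
and $K$ is large, \eqref{sizes} gives $t\kappa^\ell\le t^{-\eta/8}\le
\eps^2$ and $D\le t^{2a+\eta/2}$. Divide the interval
$(x_0,x_0+t^{2a+\eta}]$ into blocks of $2\ell+2$ sites. Each block has a
barrier at its center with probability $\delta^{2\ell}$, independently
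of the others. So there is a barrier $b$ in the interval, except with
probability $\exp(2-t^{\eta/2})\le\exp(-t^{\eta/3})$.

The identity $\dot\Phi_b=j_b+\dot\Psi_b$ is local and holds on $\mathbb
Z$ as well. Since $|\psi_x(s)|\le1$ at all times, \eqref{main2} gives
$$
N_b(s)\le N_b(0)+C\eps\ell^2\lambda+\eps^2\ .
$$
Finally $\eps\ell^2\lambda\le9\eps^{1-2a}/\lambda$, and $\lambda$ is
large.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

\subsection{The proof}

Relabel the sites so that $b=0$, and put
$\Lambda=\{-\ell+1,\dots,\ell\}$. We regard $u_x=\psi_x$ and
$v_x=\bar\psi_x$ as independent complex variables, and write $Z=(u,v)$.
The Poisson bracket is
$$
\{F,G\}=-i\sum_x\big(\partial_{u_x}F\,\partial_{v_x}G
-\partial_{v_x}F\,\partial_{u_x}G\big)\ ,
$$
so that $\dot F=\{F,H\}$. The Hamiltonian vector field of $F$ is denoted
by $X_F$.

Let $H_\Lambda$ be the sum of the terms of $H$ which involve only sites
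of $\Lambda$. We split it as $H_\Lambda=h+V$, where
\begin{align*}
h&=\sum_{x=1}^\ell u_xv_x\ ,\\
V&=\sum_{x\in\Lambda}\Big(\omega'_xu_xv_x+\frac g2u_x^2v_x^2\Big)
-\tau\sum_{x=-\ell+1}^{\ell-1}(u_xv_{x+1}+v_xu_{x+1})\ .
\end{align*}
Here $\omega'_x=\omega_x$ for $x\le0$ and $\omega'_x=\omega_x-1$ for
$x\ge1$. At a barrier $|\omega'_x|\le\delta$ on $\Lambda$.

Put
\begin{equation}\label{E}
m:=2n+4\ ,\qquad E:=(1+4/\mu)\,m\ ,\qquad
|Z|:=E^{-1/2}\max_x\max(|u_x|,|v_x|)\ ,
\end{equation}
and let $\B_r$ be the complex ball $|Z|\le r$. Vector fields are
measured in the same norm. We have $\ell\le n\le2\ell\lambda$ and $E\le
C\ell\lambda$. By choosing $c_0$ small we ensure that
\begin{equation}\label{small}
\eps\le\eps E\le\delta\ .
\end{equation}
The perturbative part of the argument is the following lemma, proved in
Sect.~\ref{sec:lemma}.

\begin{lemma}\label{lem:main}
There is a polynomial $\Psi$ in the variables of $\Lambda$, of degree at
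most $2n+2$ and real for $v=\bar u$, such that on $\B_2$
\begin{align}
|\Psi|&\le C\ell E\eps\ ,\label{La}\\
|\{h+\Psi,H_\Lambda\}|&\le E\,3^{-n}\ ,\label{Lb}\\
\max\big(|\partial_{u_x}\Psi|,|\partial_{v_x}\Psi|\big)&\le
\sqrt E\,\frac{(250\,n\eps)^{\ell-1}}{(\ell-1)!}
\qquad\text{for }x=\ell\text{ and }x=-\ell+1\ .\label{Lc}
\end{align}
\end{lemma}

The passage to the Gibbs norm is provided by a second lemma, proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:measure}
Let $4\beta\eps\le\mu$. For every real polynomial $F$, every site $x$
and every integer $k\ge1$,
\begin{equation}\label{poinc}
\Var F\le\mu^{-1}\|\nabla F\|^2\ ,\qquad
\langle I_x^k\rangle\le(2k/\mu)^k\ .
\end{equation}
If $F$ has degree at most $m$ and depends on at most $2\ell+2$ sites,
then
\begin{equation}\label{grad}
\|\nabla F\|^2\le\frac{C\ell}E\ \sup_{\B_2}|F|^2\ .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:main}]
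Let $\Phi=N_0+\Psi$. The only term of $H$ which does not commute with
$N_0$ is the hopping across the bond $(0,1)$. Therefore
$\{N_0,H\}=\{h,H_\Lambda\}$. Let $B_\partial$ be the sum of the hopping
terms across the bonds $(-\ell,-\ell+1)$ and $(\ell,\ell+1)$. Then
$$
\dot\Phi=\{h+\Psi,H_\Lambda\}+\{\Psi,B_\partial\}\ .
$$
This polynomial has degree at most $m$ and depends on the $2\ell+2$
sites named in the statement.

On $\B_2$ the first term is bounded by $E3^{-n}\le E\eps^\ell$. The
second is the sum of four products, each made of a derivative estimated
in \eqref{Lc} and a factor bounded by $2\eps\sqrt E$. Using $n\le
2\ell\lambda$ and $\ell^{\ell-1}/(\ell-1)!\le\e^\ell$, we obtain
\begin{equation}\label{supR}
\sup_{\B_2}|\dot\Phi|\le
E\eps^\ell+8E\eps\,\e^\ell(500\,\eps\lambda)^{\ell-1}\le
E\,(C\eps\lambda)^\ell\ .
\end{equation}

Now let $\Psi_b$ be the even part of $\Psi$, namely
$(\Psi(u,v)+\Psi(v,u))/2$. Since $N_0$ and $H$ are even and the exchange
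of $u$ with $v$ changes the sign of the bracket, $\dot\Phi_b$ is the odd
part of $\dot\Phi$. Thus \eqref{La} and \eqref{supR} hold for $\Psi_b$
and $\dot\Phi_b$. As $1\le E\le C\ell\lambda$, they imply \eqref{main2}.

By \eqref{grad},
$$
\|\nabla\dot\Phi_b\|^2\le C\ell E\,(C\eps\lambda)^{2\ell}\ ,\qquad
\|\nabla\Psi_b\|^2\le C\ell^3E\eps^2\le C\ell^4\lambda\eps^2\le C\ .
$$
Since $\dot\Phi_b$ has zero average, its norm is controlled by its
gradient through \eqref{poinc}. Enlarging the constant in $\kappa$ gives
\eqref{main1}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}\label{sec:lemma}

We first construct a formal integral from the logarithm of a period map.
We then bound its coefficients, and finally we estimate their dependence
on the ends of $\Lambda$.

\medskip\noindent{\it The formal integral.}
The flow $R^t$ of $h$ multiplies $u_x$ by $\e^{-it}$ and $v_x$ by
$\e^{it}$ for $x\ge1$, and leaves the other variables fixed. It is
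$2\pi$-periodic and, for real $t$, preserves the norm $|\cdot|$. Write
$V=V^0+B$, where
$$
B=-\tau(u_0v_1+v_0u_1)\ .
$$
Then $V^0$ is invariant under $R^t$, while $B\circ R^t$ has zero average
over a period.

Let $z$ be a complex parameter, and let $P_z$ be the time $2\pi$ map of
the Hamiltonian $h+zV$. In the rotating frame $Y(t)=R^{-t}Z(t)$ the
equations of motion are
\begin{equation}\label{rot}
\dot Y=z\,X_{V\circ R^t}(Y)\ ,
\end{equation}
and $P_z^j(Z)=Y(2\pi j)$ when $Y(0)=Z$. Expanding in powers of $z$, we
regard $F\mapsto F(Y(t))$ as a formal series $\U(t)$ of operators on
polynomials. With $\mathcal L_GF:=\{F,G\}$ it satisfies
$$
\dot\U(t)=z\,\U(t)\,\mathcal L_{V\circ R^t}\ ,\qquad\U(0)=1\ .
$$
Put $\U:=\U(2\pi)$, so that $\U F=F\circ P_z$.

We use the theorem of Magnus \cite{Mag}. For a formal equation
$\dot\U=z\,\U A(t)$ with $\U(0)=1$, the coefficient of $z^r$ in
$\log\U(t)$ is an $r$-fold integral of a linear combination of iterated
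commutators of $A(t_1),\dots,A(t_r)$. For $r=1$ it is $\int_0^tA$. Since
$[\mathcal L_F,\mathcal L_G]=\mathcal L_{\{G,F\}}$, it follows that
\begin{equation}\label{log}
\log\U=2\pi\sum_{r\ge1}z^r\mathcal L_{K_r}\ ,\qquad K_1=V^0\ ,
\end{equation}
where $K_r$ is an integral of iterated Poisson brackets of $r$ functions
$V\circ R^{t_i}$. So $K_r$ is a polynomial of degree at most $2r+2$,
with no constant or linear terms. It is real for $v=\bar u$, and it
depends polynomially on $\tau$.

Conservation of energy says that $(\U-1)(h+zV)=0$. Hence
$(\log\U)(h+zV)=0$, that is
$$
\{h,K_1\}=0\ ,\qquad\{h,K_{r+1}\}+\{V,K_r\}=0\quad(r\ge1)\ .
$$
We define
\begin{equation}\label{Psi}
\Psi:=V-\sum_{r=1}^nK_r=B-\sum_{r=2}^nK_r\ .
\end{equation}
Then $h+\Psi=H_\Lambda-\sum_{r\le n}K_r$, and the relations above give
\begin{equation}\label{rem}
\{h+\Psi,H_\Lambda\}=\{V,K_n\}\ .
\end{equation}

\medskip\noindent{\it Estimate of the coefficients.}
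In this step we allow $\tau$ to be complex, with $|\tau|\le\delta$. By
\eqref{small}, on $\B_3$ one has
\begin{equation}\label{XV}
|X_{V\circ R^t}|\le3\delta+27gE+6|\tau|\le36\,\delta\ .
\end{equation}
The same bound holds for $X_{V^0}$. Fix $r\le n$ and let
$$
Z\in\B_2\ ,\qquad|z|\le z_r:=\frac1{72\pi r\delta}\ ,\qquad
0\le t\le2\pi r\ .
$$
Then $|z|t\le1/(36\delta)$. So the solution of \eqref{rot} exists, is
holomorphic in $z$, and satisfies $|Y(t)-Z|\le1$.

Apply \eqref{log} to the coordinate functions. Since $\U-1=O(z)$, only
the first $r$ terms of the series of the logarithm contribute to the
order $z^r$. Thus $2\pi X_{K_r}(Z)$ is the coefficient of $z^r$ in
\begin{equation}\label{diff}
\sum_{k=1}^r\frac{(-1)^{k-1}}k\sum_{j=0}^k(-1)^{k-j}\binom kj
\big(P_z^j(Z)-Z\big)\ .
\end{equation}
This is the interpolating vector field of \cite{GV}. The moduli of the
numerical coefficients in \eqref{diff} add up to at most $2^{r+1}$.
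Cauchy's estimate on the disc $|z|\le z_r$ and the choice
$\delta=1/(1500n)$ give
\begin{equation}\label{XK}
\sup_{\B_2}|X_{K_r}|\le\frac{2^{r+1}}{2\pi z_r^r}
=\frac{(144\pi r\delta)^r}\pi\le\frac1\pi\Big(\frac r{3n}\Big)^r .
\end{equation}
We note that
\begin{equation}\label{sum}
\sum_{r=1}^n\Big(\frac r{3n}\Big)^r\le\frac1n\sum_{r\ge1}r3^{-r}\le
\frac1n\ .
\end{equation}

There are $4\ell$ variables. By \eqref{XV} and \eqref{XK}, on $\B_2$,
$$
|\{V,K_n\}|\le4\ell\cdot36\delta\sqrt E\cdot3^{-n}\sqrt E\le E3^{-n}\ .
$$
With \eqref{rem}, this proves \eqref{Lb}.

Integrating the differential of $K_r$ along a ray from the origin, and
using \eqref{XK} and \eqref{sum}, we find
$\big|\sum_{r=2}^nK_r\big|\le8\ell E/n$ on $\B_2$, for all
$|\tau|\le\delta$. At $\tau=0$ the function $V$ commutes with $h$, so
$\U=\exp(2\pi z\mathcal L_V)$ and this sum vanishes. The Schwarz lemma
in $\tau$ improves the bound to
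$$
\frac{8\ell E}n\,\frac{|\tau|}\delta\le C\ell E|\tau|\ .
$$
Since $|B|\le8E|\tau|$ on $\B_2$, \eqref{La} follows.

\medskip\noindent{\it Dependence on the end sites.}
Let again $0\le\tau\le\eps$, and let $Z$, $z$, $t$ be as above. Let
$Y^0(t)$ solve $\dot Y^0=zX_{V^0}(Y^0)$ with $Y^0(0)=Z$. This is
\eqref{rot} with the central bond cut. For this equation the logarithm
\eqref{log} equals $2\pi z\mathcal L_{V^0}$, so the analogue of
\eqref{diff} has no term of order $z^r$ when $r\ge2$. Consequently, for
$r\ge2$, we may compute $X_{K_r}$ from \eqref{diff} with $P_z^j(Z)-Z$
replaced by $Y(2\pi j)-Y^0(2\pi j)$.

Let $\Delta_x(t)$ be the norm $|\cdot|$ of the two components of
$Y(t)-Y^0(t)$ at the site $x$. For $0\le d\le\ell-1$ put
$$
A_d(t):=\max\{\Delta_x(t)\ :\ x\in\Lambda,\ x\ge1+d\text{ or }x\le-d\}\ .
$$
Both solutions stay within distance 1 of $Z$, so $A_0\le2$. At the sites
$x\ne0,1$ they obey the same equation. On $\B_3$ its on-site part has
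Lipschitz constant at most $|z|(\delta+27gE)\le28\delta|z|$. Hence, for
$d\ge1$ and any site entering $A_d$,
$$
\Delta_x(t)\le|z|\int_0^t\big(28\delta\,\Delta_x(s)+2\tau
A_{d-1}(s)\big)\,\dif s\ .
$$
As $28\delta|z|t\le1$, Gronwall's lemma gives
$A_d(t)\le6\tau|z|\int_0^tA_{d-1}(s)\,\dif s$. By induction,
$$
A_d(t)\le2\,\frac{(6\tau|z|t)^d}{d!}\le\frac2{d!}
\Big(\frac\eps{6\delta}\Big)^d=2\,\frac{(250\,n\eps)^d}{d!}\ .
$$

The two end sites correspond to $d=\ell-1$. Repeating the Cauchy
estimate \eqref{XK}, we see that for $r\ge2$ the components of $X_{K_r}$
at these sites are bounded on $\B_2$, in the norm $|\cdot|$, by
$$
\frac2\pi\Big(\frac r{3n}\Big)^r\,
\frac{(250\,n\eps)^{\ell-1}}{(\ell-1)!}\ .
$$
Since $\ell\ge2$, the term $B$ does not depend on the end sites. Summing
over $r$ by \eqref{sum} and using \eqref{Psi}, we get \eqref{Lc}.
\qed

\section{Proof of Theorems~\ref{th:cond} and \ref{th:noise}}
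\label{sec:cond}

Both proofs use the same decomposition of the total current. Fix $\ell$
as in Theorem~\ref{th:main}, and divide the positive integers into
consecutive blocks of $2\ell+2$ sites. Call a block good if its
$(\ell+1)$-th site is an $\ell$-barrier. Blocks are good independently,
with probability $\delta^{2\ell}$. Let $b_1<b_2<\dots$ be the barriers
of the good blocks, and put $b_0=0$ and $d_k=b_k-b_{k-1}$.

For $k\ge2$ the $d_k$ are independent, and each is $2\ell+2$ times a
geometric variable. Their mean is $D$, and their second and third
moments are at most $2D^2$ and $6D^3$. Let $M$ be the number of good
blocks contained in $[1,L]$. By the strong law of large numbers, almost
surely $M/L\to1/D$ and
\begin{equation}\label{lln}
\limsup_{L\to\infty}\frac1L\sum_{k\le M+1}d_k^2\le2D\ ,\qquad
\limsup_{L\to\infty}\frac1L\sum_{k\le M+1}d_k^3\le6D^2\ .
\end{equation}
There are countably many pairs $(\ell,n)$, so one set of full
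probability serves for all of them.

For $1\le x\le L$ let $\rho_x=x-b_k$, where $k\le M$ is the largest
index with $b_k<x$. Since $L-b_M\le2d_{M+1}$, one has
$\sum_x\rho_x^2\le8\sum_{k\le M+1}d_k^3$. The current $J$ is the time
derivative of
$$
\sum_xxI_x=\sum_x\rho_xI_x+\sum_{k=1}^Md_kN_{b_k}\ .
$$
Writing $N_{b_k}=\Phi_{b_k}-\Psi_{b_k}$, we obtain
\begin{equation}\label{dec}
J=\dot U+G\ ,\qquad U:=\sum_x\rho_xI_x-\sum_{k=1}^Md_k\Psi_{b_k}\ ,
\qquad G:=\sum_{k=1}^Md_k\dot\Phi_{b_k}\ .
\end{equation}
Here $U$ is even and $G$ is odd, so $\langle G\rangle=0$. The terms with
different $k$ depend on disjoint blocks, and therefore their gradients
are orthogonal. From \eqref{poinc}, \eqref{main1} and \eqref{lln} we get
\begin{equation}\label{UG}
\limsup_{L\to\infty}\frac{\Var U}L\le CD^2\ ,\qquad
\limsup_{L\to\infty}\frac{\|G\|^2}L\le CD\kappa^{2\ell}\ .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:cond}]
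Integrate \eqref{dec} in time. By the invariance of the measure,
$$
\Big\|\int_0^tJ(s)\,\dif s\Big\|\le2(\Var U)^{1/2}+t\|G\|\ .
$$
Thus \eqref{UG} gives, for every $t>0$,
\begin{equation}\label{master}
t\,\sigma(t)\le C\big(D^2+t^2D\kappa^{2\ell}\big)\ .
\end{equation}

Let $K\ge4$ and $K\lambda\le\ln t\le\eps^{-a}$, and choose
$\ell=\lceil\ln t/((1+a)\lambda)\rceil$. Then $\ell\ge2$ and
$$
\frac{\ln t}{1+a}\le\ell\lambda\le
\Big(\frac1{1+a}+\frac1K\Big)\ln t\le3\eps^{-a}\ .
$$
For small $\theta$, \eqref{sizes} gives
$$
D^2\le t^{(4a+2\theta)\left(\frac1{1+a}+\frac1K\right)}\ ,\qquad
t^2D\kappa^{2\ell}\le t^{2-\frac{2-2a-3\theta}{1+a}}
=t^{\frac{4a+3\theta}{1+a}}\ .
$$
If $\theta$ is small and $K$ is large, both exponents are at most
$4a/(1+a)+\eta/2$. For small $\eps$ the constant in \eqref{master} is
absorbed by $t^{\eta/2}$. Dividing by $t$ we obtain \eqref{cond}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:noise}]
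For $\beta=0$ the $\psi_x$ are independent complex Gaussian variables.
Let $\Pi_x$ be the average over the phase of $\psi_x$, and let
$\Pi=\prod_x\Pi_x$. The process has generator $\mathcal A+\gamma S$,
where $\mathcal A=\{\cdot,H\}$ is skew-adjoint and $S=\sum_x(\Pi_x-1)$
is bounded and self-adjoint. Put
$$
\D(F):=-\langle F\,SF\rangle=\sum_x\|F-\Pi_xF\|^2\ .
$$
The $\Pi_x$ are commuting orthogonal projections, so $\|F-\Pi
F\|^2\le\D(F)$. The Gaussian Poincar\'e inequality at each site gives
$\D(F)\le C\|\nabla F\|^2$. Since the actions are invariant under the
$\Pi_x$, it follows from \eqref{main1} and \eqref{lln} that
\begin{equation}\label{DU}
\limsup_{L\to\infty}\frac{\D(U)}L=\limsup_{L\to\infty}\frac1L\,
\D\Big(\sum_kd_k\Psi_{b_k}\Big)\le CD\ .
\end{equation}

For $s>0$ let $f=(s-\mathcal A-\gamma S)^{-1}J$. The integral in the
definition of $\sigma_\gamma$ is
$$
Q:=\langle Jf\rangle=s\|f\|^2+\gamma\D(f)\ .
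$$
We estimate it using $J=\mathcal AU+G$. We have $\langle f\rangle=0$,
and $\langle UJ\rangle=0$ by parity. Therefore
$$
\langle f\mathcal AU\rangle=\langle U(J-sf+\gamma Sf)\rangle\le
s\,(\Var U)^{1/2}\|f\|+\gamma\,\D(U)^{1/2}\D(f)^{1/2}\ .
$$
Since $G$ is odd, $\Pi G=0$, and so
$$
\langle Gf\rangle=\langle G(f-\Pi f)\rangle\le\|G\|\,\D(f)^{1/2}\ .
$$
Adding these bounds and applying the Cauchy--Schwarz inequality, we find
$$
Q\le s\Var U+2\gamma\,\D(U)+\frac2\gamma\|G\|^2\ .
$$
Divide by $L$, and let first $L\to\infty$ and then $s\to0$. By
\eqref{UG} and \eqref{DU},
\begin{equation}\label{master2}
\sigma_\gamma\le CD\Big(\gamma+\frac{\kappa^{2\ell}}\gamma\Big)\ .
\end{equation}

Let $K\ge2$ and $K\lambda\le\ln(1/\gamma)\le\eps^{-a}$, and choose
$\ell=\lceil\ln(1/\gamma)/\lambda\rceil$. By \eqref{sizes},
$$
D\le\gamma^{-(2a+\theta)(1+1/K)}\ ,\qquad
\kappa^\ell\le\gamma^{1-\theta}\ .
$$
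Inserting these bounds in \eqref{master2}, with $\theta$ small, $K$
large and $\eps$ small, we obtain \eqref{noise}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:measure}}\label{app}

We use two inequalities of Brascamp and Lieb
\cite[Theorems 4.1 and 5.1]{BL}. Let a probability measure on
$\mathbb R^d$ have density proportional to $\e^{-W}$, with $W$ smooth
and $W''\ge\mu$ as a quadratic form. Then $\Var F\le\mu^{-1}\|\nabla
F\|^2$. Moreover, the centered even moments of each coordinate do not
exceed those of a Gaussian variable of variance $1/\mu$.

In our case $W=\beta H+\mu N$. The Hessian of $\mu N$ is $2\mu$, that of
the hopping part of $H$ is at least $-4\tau$, and the on-site part of
$H$ is convex. So $W''\ge\mu$ when $4\beta\eps\le\mu$, and the first
inequality in \eqref{poinc} follows. The coordinates are centered,
because $W$ is invariant under $\psi\mapsto-\psi$. Hence
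$$
\langle I_x^k\rangle\le2^{k-1}\big\langle({\rm Re}\,\psi_x)^{2k}+
({\rm Im}\,\psi_x)^{2k}\big\rangle\le\frac{2^k(2k-1)!!}{\mu^k}\le
\Big(\frac{2k}\mu\Big)^k .
$$

To prove \eqref{grad}, let $F'$ be any of the partial derivatives
$\partial_{u_x}F$, $\partial_{v_x}F$, and let $Z$ collect the variables
on which $F$ depends. By Cauchy's estimate, $|F'|\le
E^{-1/2}\sup_{\B_2}|F|$ on $\B_1$. For $|Z|>1$ apply the maximum
principle to $\zeta\mapsto\zeta^{-m}F'(\zeta Z/|Z|)$ in the region
$|\zeta|\ge1$, where this function is holomorphic and bounded. We
obtain, for all $Z$,
$$
|F'(Z)|\le\max(1,|Z|)^m\,E^{-1/2}\sup_{\B_2}|F|\ .
$$
Since $E\ge4m/\mu$ and $m\ge2\ell+2$, the moment bound gives
$$
\big\langle\max(1,|Z|)^{2m}\big\rangle\le1+\sum_x
\big\langle(I_x/E)^m\big\rangle\le1+(2\ell+2)2^{-m}\le2\ ,
$$
where the sum runs over the sites on which $F$ depends. Finally
$|\nabla F|^2=4\sum_x|\partial_{v_x}F|^2$ at real points, and this sum
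has at most $2\ell+2$ terms. This proves \eqref{grad}.
\qed

\end{document}
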